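\documentclass[reqno,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsfonts,mathtools,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{xpl}[thm]{Example}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\Y}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\esup}{ess\,sup}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{\textbf{#1}}}

\title{Partial regularity of $L^\infty$-optimal transport maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the regularity of the $\infty$-cyclically monotone solutions of
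\[
\min_{\Pi(\mu,\nu)}\ \gamma\text{-}\esup c(x,y)
\]
between positive H\"older densities, for $c(x,y)=|x-y|$ and for smooth, twisted, nondegenerate costs. We prove that the optimal map $T$ is a homeomorphism between open dense sets, and that it is bi-H\"older near almost every point at which $u(x)=c(x,T(x))$ is positive and has nonzero gradient. If the densities are smooth, $T$ is a smooth diffeomorphism near these points, and the level sets of $u$ evolve by a parabolic Monge--Amp\`ere equation. Examples show that the critical set of $u$ has to be excluded: in contrast with the costs $|x-y|^p$, $1<p<\infty$, the singular set may have positive measure.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mu$ and $\nu$ be compactly supported probability measures on $\R^d$, $d\ge2$, and let $c$ be a nonnegative continuous cost. The $L^\infty$-optimal transport problem is
\[
\min_{\gamma\in\Pi(\mu,\nu)}\ \gamma\text{-}\esup_{(x,y)} c(x,y),\tag{P$_\infty$}
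\]
where $\Pi(\mu,\nu)$ is the set of measures on $\R^d\times\R^d$ with marginals $\mu$ and $\nu$. For $c(x,y)=|x-y|$ its value is the distance $W_\infty(\mu,\nu)$. It is the limit as $p\to\infty$ of the problems
\[
\min_{\gamma\in\Pi(\mu,\nu)}\Big(\int c^p\,d\gamma\Big)^{1/p}.\tag{P$_p$}
\]
Only the largest cost matters in (P$_\infty$), so an arbitrary minimizer need not have any structure. Champion, De Pascale and Juutinen \cite{CDJ} singled out the \emph{$\infty$-cyclically monotone} (ICM) plans. These are the plans whose restrictions are all optimal, and they include every cluster point of solutions of (P$_p$). For the Euclidean distance and an absolutely continuous $\mu$, it is shown in \cite{CDJ} that an ICM plan is induced by a map $T$. Jylh\"a \cite{Jyl} extended this to strictly quasiconvex functions of $y-x$, and Brizzi, De Pascale and Kausamo \cite{BDK} identified the twist condition behind these results.

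For integral costs the optimal map is generated by a potential which solves a Monge--Amp\`ere equation, and this leads to the regularity theory of Caffarelli \cite{Caf} and of Ma, Trudinger and Wang \cite{MTW}. With no convexity or curvature assumption, the map between positive H\"older densities is still a diffeomorphism outside closed null sets. This was proved by Figalli and Kim \cite{FK} for the quadratic cost (see also \cite{GO}) and by De Philippis and Figalli \cite{DF} for general costs.

For (P$_\infty$) even a useful potential is hard to find. The dual problem of Barron, Bocea and Jensen \cite{BBJ} always has trivial solutions. Nontrivial ones were built in dimension one by De Pascale and Louet \cite{DL}. Recently De Pascale and Pegon \cite{DP} obtained, for the cost $-x\cdot y$, a quasiconvex potential that prescribes the direction of transport. To our knowledge it has not been known, for $d\ge2$ and smooth densities, whether $T$ has to be continuous on any open set.

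In this paper we develop a regularity theory for ICM plans between positive H\"older densities on arbitrary bounded open sets. The central object is the cost paid at $x$, namely $u(x)=c(x,T(x))$. Our main result, Theorem \ref{main}, says that $T$ is always a homeomorphism between open dense sets, and that it is bi-H\"older near almost every point where $u>0$ and $\nabla u\neq0$. If the densities are smooth, $T$ is a smooth diffeomorphism near these points. For the Euclidean distance we then have
\begin{equation}\label{pde}
\begin{gathered}
T(x)=x+u(x)n(x),\qquad n=\pm\frac{\nabla u}{|\nabla u|},\\
f=g(T)\,(1\pm|\nabla u|)\prod_{i=1}^{d-1}(1+u\,k_i),
\end{gathered}
\end{equation}
where $f,g$ are the densities and the $k_i$ are the eigenvalues of $Dn$ on $n^\perp$, that is, the principal curvatures of the level sets of $u$. Since $1/|\nabla u|$ is the normal velocity of these level sets, \eqref{pde} is a flow of Gauss curvature type. The elliptic equation of the integral theory has become parabolic, with the cost in the role of time.

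The critical points of $u$ cannot be included. In Example \ref{notC1} the measures are uniform and the only optimal map is not $C^1$ on any open set. In Example \ref{fat} the densities are H\"older continuous on two cubes, and the discontinuities of an ICM map accumulate on a set of nearly full measure. Thus the theorem of \cite{DF}, which applies to both pairs of measures for every cost $|x-y|^p$ with $1<p<\infty$, is false for $p=\infty$. We do not know whether the discontinuities can accumulate on a set of positive measure for smooth densities, or whether the critical set is negligible for generic data.

The plan of the proof, a blow-up at almost every point followed by an $\eps$-regularity theorem, is that of \cite{DF}. Our potentials are a minimax version of Rockafellar's chains \cite{Roc}; chains are also used in \cite{DP}. The blow-up is parabolic and relies on Krylov's form of Alexandrov's theorem \cite{Kry}. The improvement of flatness follows the small perturbation method of Savin \cite{Sav} and its parabolic version by Wang \cite{Wan}. Their theorems do not apply directly, because our solutions may jump in time and can only be tested with global test functions, so we give a complete argument. Maps of the form $\varphi\nabla\varphi/|\nabla\varphi|$, related to the Gauss curvature flow, were studied for a different problem by Bogachev and Kolesnikov \cite{BK}.

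\section{Basic definitions and main theorem}

For $\Gamma\subset\R^d\times\R^d$ we write $\Gamma(x)=\{y:(x,y)\in\Gamma\}$ and $\Gamma^{-1}(y)=\{x:(x,y)\in\Gamma\}$. By \emph{$\Gamma$ over $O$} we mean $\Gamma\cap(O\times\R^d)$.

\begin{dfn}
A set $\Gamma$ is ICM if, for all $(x_1,y_1),\dots,(x_k,y_k)\in\Gamma$ and with $y_{k+1}=y_1$,
\[
\max_i c(x_i,y_i)\le\max_i c(x_i,y_{i+1}).
\]
A plan is ICM if it is concentrated on an ICM set.
\end{dfn}

For a continuous cost the support of an ICM plan is an ICM set. Moreover, the weak cluster points as $p\to\infty$ of minimizers of (P$_p$) are ICM minimizers of (P$_\infty$) \cite{CDJ,Jyl}. We make the following assumptions, which are symmetric in $x$ and $y$ and hold for $c(x,y)=|x-y|$.
\begin{enumerate}[({A}1)]
\item $\mu$ and $\nu$ are concentrated on bounded open sets $\Omega$ and $\Omega^*$, where they have positive densities $f,g\in C^{0,\sigma}_{\rm loc}$, with $0<\sigma<1$.
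\item $c:\R^d\times\R^d\to[0,\infty)$ is continuous, and $C^\infty$ in $\{c>0\}$. In this set $\nabla_xc\ne0$, $\nabla_yc\neq0$, and the bilinear form $D^2_{xy}c$ is nondegenerate on $(\nabla_xc)^\perp\times(\nabla_yc)^\perp$.
\item Suppose that $c(x,y)=c(x,\tilde y)$, and that either this value is $0$ or $\nabla_xc(x,y)$ is a positive multiple of $\nabla_xc(x,\tilde y)$. Then $y=\tilde y$. The same holds with the roles of $x$ and $y$ exchanged.
\end{enumerate}
Condition (A3) is the twist condition of \cite{BDK}. No quasiconvexity is required. We fix an ICM plan $\gamma\in\Pi(\mu,\nu)$ and put $\Gamma=\supp\gamma$, a compact set with projections $\overline\Omega$ and $\overline{\Omega^*}$.

\begin{dfn}
A pair $(x,y)\in\Omega\times\Omega^*$ is \emph{simple} if $\Gamma(x)=\{y\}$ and $\Gamma^{-1}(y)=\{x\}$. We then call $x$ simple and write $y=T(x)$. For all $x\in\overline\Omega$ and $y\in\overline{\Omega^*}$ we set
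\[
u(x)=\max_{y\in\Gamma(x)}c(x,y),\qquad u^*(y)=\max_{x\in\Gamma^{-1}(y)}c(x,y).
\]
A point $x$ is \emph{noncritical} if $u(x)>0$ and $u$ is differentiable at $x$ with $\nabla u(x)\ne0$. The \emph{regular set} $R$ is the union of the open sets $O\subset\Omega$ over which $\Gamma$ is the graph of a continuous injective map into $\Omega^*$.
\end{dfn}

By compactness, if $(\bar x,\bar y)$ is simple and $(x,y)$ varies in $\Gamma$, then $x\to\bar x$ if and only if $y\to\bar y$. We use this fact constantly.

\begin{lmm}\label{simple}
The plan $\gamma$ is concentrated on simple pairs.
\end{lmm}

\begin{proof}
This is the density point argument of \cite{CDJ,BDK}. For each ball $B$ with rational centre and radius, discard the points of the compact set $\Gamma^{-1}(\overline B)$ that are not density points of it. Let $x$ lie outside the resulting null set, and let $\tilde y\in\Gamma(x)$ and $|e|=1$. Then there are $(x_k,y_k)\in\Gamma$ converging to $(x,\tilde y)$ with $x_k\ne x$ and $(x_k-x)/|x_k-x|\to e$.

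Suppose that $\Gamma(x)$ contains two points $y\neq\tilde y$, with $c(x,y)\ge c(x,\tilde y)$. By (A3) we have $c(x,y)>0$, and we can choose $e$ with $\nabla_xc(x,y)\cdot e<0$ and, if the two costs are equal, also $\nabla_xc(x,\tilde y)\cdot e>0$. For large $k$ we get $c(x_k,y)<c(x,y)$. Moreover $c(x,y_k)<c(x,y)$ if the two costs differ, and $c(x,y_k)<c(x_k,y_k)$ if they are equal. So the pairs $(x,y)$ and $(x_k,y_k)$ violate the ICM condition. The same argument applies to $\Gamma^{-1}$.
\end{proof}

\begin{rmk}\label{symmetric}
Let $O$ be as in the definition of $R$, and let $O^*$ be its image, which is open by invariance of domain. By Lemma \ref{simple}, the restriction of $\gamma$ to $\R^d\times O^*$ is concentrated on the graph over $O$, which is closed in $\R^d\times O^*$. Hence all points of $R$ are simple, $T$ is a homeomorphism from $R$ onto an open set $R^*$, and $R^*$ is the regular set of the reversed plan.
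\end{rmk}

\begin{lmm}\label{cone}
Let $(\bar x,\bar y)$ be simple with $u(\bar x)>0$. There are an open convex cone $\K$ and a constant $C$ such that, for $x,x_1$ near $\bar x$ with $x_1-x\in\K$ and for $y$ near $\bar y$,
\begin{equation}\label{conemono}
c(x_1,y)<c(x,y),\qquad u(x)\le u(x_1)+C|x_1-x|.
\end{equation}
Consequently $u$ is differentiable almost everywhere in $\{u>0\}$.
\end{lmm}

\begin{proof}
The first inequality holds for a narrow cone around $-\nabla_xc(\bar x,\bar y)$. If $y\in\Gamma(x)$ and $y_1\in\Gamma(x_1)$, the ICM condition then forces
\[
c(x,y)\le c(x,y_1)\le c(x_1,y_1)+C|x_1-x|,
\]
which gives the second. Thus, near $\bar x$ and in suitable linear coordinates, $u$ plus a linear function is nondecreasing in each variable. Such functions are differentiable almost everywhere \cite{CC}.
\end{proof}

We now introduce the potentials. Given a base point $(x_0,y_0)\in\Gamma$, let
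\begin{align*}
\varphi(x)&=\inf\max\{c(x,y_k),\,c(x_k,y_{k-1}),\dots,c(x_1,y_0)\},\\
\psi(y)&=\inf\max\{c(x_k,y),\,c(x_{k-1},y_k),\dots,c(x_0,y_1)\},
\end{align*}
where the infima run over $k\ge0$ and $(x_1,y_1),\dots,(x_k,y_k)\in\Gamma$. These functions inherit the modulus of continuity of $c$. Applying this to $\max\{c,t\}$ with $t>0$, we see that they are locally Lipschitz where they are positive. The next lemma holds for any compact ICM set and any continuous cost.

\begin{lmm}\label{potentials}
Let $(x,y)\in\Gamma$. Then:
\begin{enumerate}[(a)]
\item $\varphi(x)\le c(x,y_0)$ and $\psi(y)\le c(x_0,y)$;
\item $\varphi(\tilde x)\le\max\{\varphi(x),c(\tilde x,y)\}$ and $\psi(\tilde y)\le\max\{\psi(y),c(x,\tilde y)\}$ for all $\tilde x,\tilde y$;
\item $c(x,y)\le\max\{\varphi(x),\psi(y)\}$;
\item if $u$ is defined and at most $t$ on the segment $[x_0,x]$, then $\varphi(x)\le t$ and $\psi(y)\le t$.
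\end{enumerate}
\end{lmm}

\begin{proof}
For (a) take $k=0$, and for (b) append $(x,y)$ to a chain. A chain for $\varphi(x)$ and a chain for $\psi(y)$ together form a cycle through $(x,y)$ and $(x_0,y_0)$, so (c) is the ICM condition. For (d), use pairs of $\Gamma$ over finer and finer subdivisions of the segment, and the uniform continuity of $c$.
\end{proof}

\noindent\textbf{Notation.} We write $x=(x',x_d)$, $\delta_rx=(rx',r^2x_d)$ and $\|x\|=\max\{|x'|,|x_d|^{1/2}\}$. The model cost and the model maps are
\[
c_0(x,y)=x_d-y_d+\tfrac12|x'-y'|^2,\qquad \Lambda_\beta x=(x',(1-\beta)x_d).
\]
Notice that $c_0(x,\Lambda_\beta x)=\beta x_d$.

The main theorem rests on the following three results, which are proved in Sections \ref{sec:blow}, \ref{sec:flat} and \ref{sec:crit}.

\begin{prp}\label{blowup}
For almost every noncritical $\bar x$, with $\bar y=T(\bar x)$ and $\bar t=u(\bar x)$, we have $\nabla u(\bar x)=\beta\nabla_xc(\bar x,\bar y)$ for some $\beta\in(-\infty,0)\cup(0,1)$. Moreover, there are smooth coordinates centred at $\bar x$ and at $\bar y$ in which the densities satisfy $f(0)=(1-\beta)g(0)$, and
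\begin{gather*}
c(x,y)=\bar t+c_0(x,y)+O(\|x\|^3+\|y\|^3),\\
\|y-\Lambda_\beta x\|=o(\|x\|+\|y\|)\quad\text{as }\Gamma\ni(x,y)\to(0,0).
\end{gather*}
\end{prp}

The $\eps$-regularity theorem is local, and is independent of (A1)--(A3).

\begin{thm}\label{epsreg}
Let $\beta,\sigma\in(0,1)$ and $K=100/\beta$. There is $\eps>0$ with the following property. Let $c$ be smooth on $B_{2K}\times B_{2K}$, and let $\Gamma$ be a compact ICM subset of this set. Let $\gamma$ be a finite measure concentrated on $\Gamma$, whose first marginal has density $f$ in $B_K$ and whose second marginal has density $g$ in $\Lambda_\beta B_K$. Assume that
\[
\|c-c_0\|_{C^3}+\|f-(1-\beta)\|_{C^{0,\sigma}}+\|g-1\|_{C^{0,\sigma}}+\max_\Gamma|y-\Lambda_\beta x|\le\eps.
\]
Then, over a neighbourhood of $0$, $\Gamma$ is the graph of an injective map which is $\frac12$-H\"older continuous together with its inverse. If $f$ and $g$ are smooth, this map is a smooth diffeomorphism.
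\end{thm}

\begin{prp}\label{critical}
Let $(\bar x,\bar y)$ be simple with $u(\bar x)>0$. If $\nabla u=0$ almost everywhere near $\bar x$ and $\nabla u^*=0$ almost everywhere near $\bar y$, then $u$ is constant near $\bar x$ and $\bar x\in\overline R$.
\end{prp}

\begin{thm}\label{main}
Assume \textup{(A1)--(A3)}, and let $\gamma\in\Pi(\mu,\nu)$ be any ICM plan.
\begin{enumerate}[(i)]
\item The open sets $R$ and $R^*$ are dense in $\Omega$ and $\Omega^*$, and $T:R\to R^*$ is a homeomorphism.
\item The function $u$ is differentiable almost everywhere in $\{u>0\}$. Almost every noncritical point $x$ belongs to $R$, and $\nabla u(x)$ is parallel to $\nabla_xc(x,T(x))$. Near $x$, the map $T$ is $\frac12$-H\"older continuous with a $\frac12$-H\"older inverse.
\item If $f$ and $g$ are smooth, then $T$ is a smooth diffeomorphism near almost every noncritical point.
\end{enumerate}
In particular, if $u>0$ and $\nabla u\ne0$ almost everywhere, then the relatively closed set $\Omega\setminus R$ is negligible.
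\end{thm}

\begin{proof}
Let $\bar x$ be as in Proposition \ref{blowup}. If $\beta<0$, we exchange the roles of $x$ and $y$ and change the signs of $x_d$ and $y_d$. This preserves $c_0$ and replaces $\beta$ by $-\beta/(1-\beta)\in(0,1)$. By Remark \ref{symmetric} we may therefore assume that $0<\beta<1$.

Dilate both variables by $\delta_r^{-1}$, replace $c$ by $r^{-2}(c-\bar t)$, divide $\gamma$ by $r^{d+1}g(0)$, and restrict to $\overline B_{3K/2}\times\overline B_{3K/2}$. These operations preserve the ICM property. Since $(\bar x,\bar y)$ is simple, for small $r$ the restriction keeps all pairs with $x\in B_K$ or $y\in\Lambda_\beta B_K$. So Theorem \ref{epsreg} applies for small $r$. With Lemma \ref{cone}, this proves (ii) and (iii).

To prove (i), suppose that a ball $O\subset\Omega$ does not meet $R$. If $u=0$ almost everywhere in $O$, then $c=0$ on $\Gamma$ over $O$. By (A3), $\Gamma$ is then the graph over $O$ of an injective map, which is continuous by compactness. So the simple points of $O$ are regular, a contradiction. Hence there is a simple $\bar x\in O$ with $u(\bar x)>0$, and a neighbourhood of $T(\bar x)$ does not meet $R^*$. By (ii), applied to $\gamma$ and to the reversed plan, the assumptions of Proposition \ref{critical} hold, and we reach a contradiction again. Thus $R$ is dense, and so is $R^*$ by symmetry.
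\end{proof}

\begin{rmk}
For $c(x,y)=|x-y|$ and smooth densities, (ii) and (iii) give $T=\mathrm{id}+un$ with $n=\pm\nabla u/|\nabla u|$. The matrix $DT=I+n\otimes\nabla u+uDn$ is block triangular with respect to $n$ and $n^\perp$, so the Jacobian equation is \eqref{pde}. Its factors are positive, because $\beta<1$ and because the matrix $M$ in the next section is positive definite.
\end{rmk}

\section{On the blow-up at noncritical points}\label{sec:blow}

Let $c(\bar x,\bar y)=\bar t>0$. Take $x_d=c(x,\bar y)-\bar t$ and $y_d=\bar t-c(\bar x,y)$ as last coordinates near $\bar x$ and $\bar y$. Then $c-\bar t-x_d+y_d$ vanishes when $x=0$ and when $y=0$. By (A2), after a linear change of $y'$,
\begin{equation}\label{normal}
c(x,y)=\bar t+x_d-y_d-x'\cdot y'+O(\|x\|^3+\|y\|^3).
\end{equation}
We call these \emph{normal coordinates}.

The following lemma goes back to Krylov \cite[Appendix 2]{Kry}. We include a proof, since our functions are discontinuous in $t$.

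\begin{lmm}\label{krylov}
Let $h(x',t)$ be bounded on a box, monotone in $t$, and such that $h+C|x'|^2$ is convex in $x'$. For almost every $(\bar x',\bar t)$ there is a function $P$, the sum of a polynomial of degree at most two in $x'$ and a multiple of $t$, such that $h=P+o(|x'-\bar x'|^2+|t-\bar t|)$.
\end{lmm}

\begin{proof}
We may assume $C=0$. The derivatives $D^2_{x'}h$ and $\partial_th$ are Radon measures. Let $(\bar x',\bar t)$ be a Lebesgue point of both with respect to parabolic cylinders, with densities $N$ and $\tau$, at which the singular parts have density zero. Let $q$ be a subgradient of $h(\cdot,\bar t)$ at $\bar x'$, and set
\[
h_r(x',t)=r^{-2}\big(h(\bar x'+rx',\bar t+r^2t)-h(\bar x',\bar t)-rq\cdot x'\big).
\]
Then $D^2_{x'}h_r\to N$ and $\partial_th_r\to\tau$ locally in total variation. By Poincar\'e's inequality there are affine functions $l_r(x')$ such that $h_r-l_r\to\frac12Nx'\cdot x'+\tau t$ in $L^1_{\rm loc}$. Convexity and monotonicity make this convergence locally uniform. Since $h_r(\cdot,0)\ge0=h_r(0,0)$, it follows that $l_r\to0$.
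\end{proof}

\begin{proof}[Proof of Proposition \ref{blowup}]
\step{Step 1}: \emph{choice of a potential.}
Fix a countable dense subset of $\Gamma$. Let $\bar x$ be simple and noncritical, and put $\bar z=(\bar x,\bar y)$. Choose a unit vector $e$ with $\nabla u(\bar x)\cdot e<0$ and $\nabla_xc(\bar z)\cdot e\neq0$. In the countable set, choose a base point $(x_0,y_0)$ such that $x_0-\bar x$ is small and has direction close to $e$. Then $u<\bar t$ on $[x_0,\bar x)$, and Lemma \ref{potentials} gives $\max\{\varphi(\bar x),\psi(\bar y)\}=\bar t$.

If $\nabla_xc(\bar z)\cdot e<0$, then $\psi(\bar y)\le c(x_0,\bar y)<\bar t$, and we set $\iota=1$. Otherwise $\varphi(\bar x)\le c(\bar x,y_0)<c(x_0,y_0)<\bar t$, and we set $\iota=-1$. Let
\[
v(x,y)=\max\{\varphi(x),\psi(y)\}.
\]
On the neighbourhood $W=\{\iota(\varphi(x)-\psi(y))>0\}$ of $\bar z$ we have $v=\varphi$ if $\iota=1$, and $v=\psi$ if $\iota=-1$. By Lemma \ref{potentials}, for $z=(x,y)$ and $z_1=(x_1,y_1)$ in $\Gamma\cap W$,
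\begin{equation}\label{order}
c(z)\le v(z),\qquad\qquad c(x_1,y)<v(z)\ \Longrightarrow\ \iota v(z_1)\le\iota v(z).
\end{equation}

\step{Step 2}: \emph{expansion of the potential.}
From a countable dense set of orthonormal frames, choose one in which $\partial_du(\bar x)\neq0$ and $\partial_{x_d}c(\bar z)>0$. Choose small rational boxes $X=X'\times J\ni\bar x$, $Y\ni\bar y$ and $I\ni\bar t$ with the following properties: $X\times Y\subset W$; both $c$ and $\partial_{x_d}c$ are positive on $\overline X\times\overline Y$; and for $(x',y,t)\in\overline{X'\times Y\times I}$ the equation $c((x',x_d),y)=t$ has a solution $x_d=G(x',y,t)\in J$.

There are only countably many choices of base point, sign, frame and boxes. We fix one of them. It suffices to treat almost every point of the set $E$ of simple noncritical $x\in X$ such that $T(x)\in Y$, $u(x)=v(x,T(x))\in I$ and $\partial_du(x)\ne0$.

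Let $\Gamma_0=\{z\in\Gamma\cap(X\times Y):v(z)\in I\}$ and
\[
h(x',t)=\sup\{G(x',y_1,v(z_1)):\ z_1\in\Gamma_0,\ \iota v(z_1)<\iota t\},
\]
with $\sup\emptyset=\inf J$. This function is semiconvex in $x'$, and $\iota h$ is nondecreasing in $t$. By \eqref{order}, for $z\in\Gamma_0$ and $\iota t>\iota v(z)$,
\begin{equation}\label{sandwich}
h(x',v(z))\le x_d\le G(x',y,v(z)),\qquad G(\cdot,y,v(z))\le h(\cdot,t).
\end{equation}
The map $x\mapsto(x',u(x))$ has nonzero Jacobian on $E$. By the area formula, for almost every $\bar x\in E$ the function $h$ has at $(\bar x',\bar t)$ an expansion $P$ as in Lemma \ref{krylov}. By Fubini's theorem we may also assume that $\bar x$ is an accumulation point of $E\cap(\bar x+\R e_d)$. From \eqref{sandwich},
\[
x_d=P(x',v(z))+o(|x'-\bar x'|^2+|v(z)-\bar t|)\qquad\text{as }\Gamma\ni z\to\bar z.
\]
Taking $x\in E\cap(\bar x+\R e_d)$ we find $\partial_tP\,\partial_du(\bar x)=1$, and so $\iota\partial_tP>0$. Define $v_0$ by $P(x',v_0(x))=x_d$. Then
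\[
v(z)=v_0(x)+o(|x'-\bar x'|^2+|v_0(x)-\bar t|).
\]
Since $c\le v$ on $\Gamma$, with equality at $\bar z$, we get $\nabla u(\bar x)=\nabla v_0(\bar x)$. By \eqref{sandwich}, the functions $G(\cdot,\bar y,\bar t)$ and $P(\cdot,\bar t)$ are tangent at $\bar x'$. Therefore $\nabla u(\bar x)=\beta\nabla_xc(\bar z)$ with $\iota\beta>0$.

We now pass to normal coordinates at $\bar z$. For some symmetric matrix $M$,
\begin{equation}\label{expansion}
v(z)=\bar t+V(x)+o(\|x\|^2),\qquad V(x)=\beta\big(x_d-\tfrac12Mx'\cdot x'\big).
\end{equation}
If $\iota=1$, Lemma \ref{potentials}(b) gives $\varphi(se_d)\le\bar t+s$ for $s>0$. Hence $\beta\le1$ in both cases.

\step{Step 3}: \emph{the tangent map.}
Let $(x_k,y_k)\in\Gamma$ and $r_k\to0$ be such that $(\delta_{r_k}^{-1}x_k,\delta_{r_k}^{-1}y_k)\to(x,y)$. For $p\in\R^d$, apply \eqref{order} with $z=(x_k,y_k)$ and with $z_1\in\Gamma$ over $\delta_{r_k}p$. In the limit, \eqref{normal} and \eqref{expansion} give $x_d-y_d-x'\cdot y'\le V(x)$ and
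\[
p_d-y_d-p'\cdot y'<V(x)\ \Longrightarrow\ p_d-\tfrac12Mp'\cdot p'\le x_d-\tfrac12Mx'\cdot x'.
\]
So the affine function $p'\mapsto V(x)+y_d+p'\cdot y'$ lies below $p'\mapsto x_d+\frac12Mp'\cdot p'-\frac12Mx'\cdot x'$, and touches it at $x'$. It follows that $M\ge0$ and
\[
y=\Lambda(x):=\big(Mx',\ x_d-Mx'\cdot x'-V(x)\big).
\]
The map $\Lambda$ commutes with $\delta_r$. Choosing $r_k=\|x_k\|+\|y_k\|$, we conclude that $\|y-\Lambda(x)\|=o(\|x\|+\|y\|)$ as $\Gamma\ni(x,y)\to(0,0)$.

Let $Q=\{\|x\|\le1\}$. The compact set $\delta_r^{-1}\Gamma(\delta_rQ)$ lies in an $o(1)$-neighbourhood of $\Lambda(Q)$, and $\mu(\delta_rQ)\le\nu(\Gamma(\delta_rQ))$. Since the Jacobian of $\Lambda$ is the constant $(1-\beta)\det M$, we obtain
\[
f(0)\le g(0)(1-\beta)\det M.
\]
In particular $\beta<1$, $M>0$, and $\Lambda$ is a diffeomorphism. The same argument for $\Gamma^{-1}$ now gives the opposite inequality. Finally, replace $x'$ by $M^{1/2}x'$ and $y'$ by $M^{-1/2}y'$, and then $x_d$ by $x_d-\frac12|x'|^2$ and $y_d$ by $y_d+\frac12|y'|^2$. These changes commute with $\delta_r$, and they turn $x_d-y_d-x'\cdot y'$ into $c_0$ and $\Lambda$ into $\Lambda_\beta$.
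\end{proof}

\section{On the regularity of flat plans}\label{sec:flat}

\noindent\textbf{Notation.} In this section $z=(x',t)$, and $\nabla$ and $D^2$ act on $x'$. We write $Q_r(z_1)=\{\|z-z_1\|<r\}$, $Q_r=Q_r(0)$ and
\[
[\xi]_U=\sup_U\big(|\xi|+|\nabla\xi|+|D^2\xi|+|\partial_t\xi|\big).
\]
We fix $\beta,\sigma\in(0,1)$ and a number $\kappa>0$ which is small in terms of $d$ and $\beta$, and we put $P_*=t/\beta$. Given functions $A$ (with values in the symmetric matrices), $b$ and $H$ on the set $\{(z,a,q):z\in Q_1,\ |a-t/\beta|+|q|\le2\kappa\}$, we define
\[
\F[\xi]=\log\det(D^2\xi-A)+\log\Big(1-\frac b{\partial_t\xi}\Big)-\log H,
\]
where $A,b,H$ are evaluated at $(z,\xi,\nabla\xi)$. This operator is parabolic in the direction of decreasing $t$.

\begin{dfn}
Let $h^-\le h^+$ be functions on $Q_1$, respectively lower and upper semicontinuous. They form an \emph{$\eps$-flat solution} if the following conditions hold.
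\begin{enumerate}[({F}1)]
\item $|h^\pm-P_*|\le\eps$, and $(A,b,H)$ is within $\eps$ of $(-I,1,1-\beta)$ in $C^{0,\sigma}$.
\item $h^+(x',t)\le h^-(x_1',t_1)+5|x'-x_1'|$ whenever $t<t_1$.
\item Let $\xi$ be smooth with $[\xi-P_*]_{Q_1}\le\kappa$, and let $z_0\in Q_{1/2}$. If $\xi\le h^-$ in $Q_1\cap\{t\ge t_0\}$ with equality at $z_0$, then $\F[\xi](z_0)\le0$. If $\xi\ge h^+$ in that set with equality at $z_0$, then $\F[\xi](z_0)\ge0$.
\end{enumerate}
\end{dfn}

\begin{prp}\label{flat}
If $\eps$ is small enough, every $\eps$-flat solution satisfies $h^-=h^+=:h$ in $Q_{1/4}$. In this cylinder $h$ belongs to the parabolic H\"older class $C^{2+\sigma,1+\sigma/2}$, and $[h-P_*]_{Q_{1/4}}\le\kappa$ and $\F[h]=0$.
\end{prp}

\begin{proof}
By a polynomial we mean one of the form allowed in Lemma \ref{krylov}.

\step{Claim.} There are $\theta\in(0,\frac14)$ and $C_0$ such that the following holds for all small $\eta$. Let $h^\pm$ be $\eta^2$-flat, let $z_1\in Q_{1/4}$ and $r\le\frac14$, and let $P$ be a polynomial such that $\F[P](z_1)=0$ and
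\begin{gather}
[P-P_*]_{Q_1}\le\sqrt\eta,\qquad |h^\pm-P|\le\sqrt\eta\,\max\{r,\|z-z_1\|\}^2\ \text{ in }Q_1,\label{global}\\
|h^\pm-P|\le\eta r^{2+\sigma}\ \text{ in }Q_r(z_1).\label{local}
\end{gather}
Then there is a polynomial $P'$ such that $\F[P'](z_1)=0$, $|P'-P|\le C_0\eta r^{2+\sigma}$ in $Q_r(z_1)$, and $|h^\pm-P'|\le\eta(\theta r)^{2+\sigma}$ in $Q_{\theta r}(z_1)$.

\smallskip
We argue by contradiction along a sequence $\eta\to0$, whose index we omit. The constants $\theta$ and $C_0$ are fixed in Step 3, independently of the sequence.

\step{Step 1}: \emph{linearization.}
Put $\lambda=\eta r^\sigma$, and for a function $\zeta$ write $\zeta^r(z)=\lambda r^2\zeta(\delta_r^{-1}(z-z_1))$. Define $w^\pm:Q_1\to[-1,1]$ by $h^\pm=P+(w^\pm)^r$. Let $L$ be the linearization of $\F$ with respect to $(D^2\xi,\partial_t\xi)$ at $\xi=P$, $z=z_1$. This operator has constant coefficients and converges to
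\[
L_\infty=\Delta+\frac{\beta^2}{1-\beta}\,\partial_t.
\]
If $\lambda[\zeta]^2\to0$, then along $P+\zeta^r$ the coefficients $A,b,H$ differ from their values at $(z_1,P(z_1),\nabla P(z_1))$ by $O(\eta^2r^\sigma)=o(\lambda)$. Hence
\begin{equation}\label{linear}
\F[P+\zeta^r](z_1+\delta_rz)=\lambda\big(L\zeta(z)+o(1)\big).
\end{equation}
We deduce the following property.
\begin{enumerate}
\item[(V)] Let $U\Subset U'\subset Q_1$ be fixed open sets, and let $\zeta$ be smooth with $\lambda[\zeta]_{U'}^2\to0$. If $\zeta\le w^-$ in $U'\cap\{t\ge t_0\}$, with equality at a point $z_0\in U$, then $L\zeta(z_0)\le o(1)$. The symmetric statement holds for $w^+$.
\end{enumerate}
Indeed, take a cutoff $\chi_0\in C_c^\infty(U')$ equal to $1$ in $U$, and put $\chi_r(z)=\chi_0(\delta_r^{-1}(z-z_1))$ and
\[
\xi=P+\chi_r\zeta^r-(1-\chi_r)\sqrt\eta\,\big(r^4+|x'-x_1'|^4+(t-t_1)^2\big)^{1/2}.
\]
Then $[\xi-P_*]_{Q_1}\to0$. By \eqref{global}, $\xi$ touches $h^-$ from below at $z_1+\delta_rz_0\in Q_{1/2}$ in the sense of (F3). So (V) follows from \eqref{linear}.

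Let $\ell=\lambda^{2+1/\sigma}$. Since $r\ge\lambda^{1/\sigma}$, condition (F2) gives
\begin{equation}\label{thick}
w^+(z)\le w^-(z_*)+C\lambda\qquad\text{if }|z-z_*|\le\ell\text{ and }t<t_*.
\end{equation}

\step{Step 2}: \emph{decay of the oscillation.}
For a fixed cylinder $Q_s(\bar z)\subset Q_1$ put
\[
\omega(s)=\limsup\Big(\sup_{Q_s(\bar z)}w^+-\inf_{Q_s(\bar z)}w^-\Big).
\]
We show that $\omega(s/4)\le(1-\tau)\omega(s)$, with $\tau=\tau(d,\beta)>0$. We may assume that $\omega(s/4)>0$, and pass to a subsequence that realizes it. After a rescaling and an affine change of $w^\pm$, the cylinder is $Q_1$ and $0\le w^-\le w^+\le1$. Properties (V) and \eqref{thick} persist.

Suppose first that the set $E$ of points of $B_{1/2}\times(\frac12,\frac34)$ where $w^-\ge\frac12$ has at least half the measure of this cylinder. Let $\chi$ be the convolution of $\mathbf 1_E$ with a mollifier of scale $\ell$ supported in $\{|z|<\ell,\ t>0\}$. By \eqref{thick}, $w^-\ge\frac14$ wherever $\chi>0$. Solve
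\[
L\zeta=-\chi\ \text{ in }Q_1,\qquad \zeta=0\ \text{ for }|x'|=1\text{ and for }t=1.
\]
The maximum principle and the positivity of the Green function give
\[
0\le\zeta\le C_1\min\{1-|x'|^2,1-t\}\ \text{ in }Q_1,\qquad \zeta\ge c_1>0\ \text{ in }Q_{1/4},
\]
where $c_1$ and $C_1$ depend only on $d$ and $\beta$. Choose $\sigma'>0$ with $\ell^{-\sigma'}=\lambda^{-1/4}$. The parabolic H\"older norm of $\chi$ with exponent $\sigma'$ is at most $C\lambda^{-1/4}$. By the Schauder estimates \cite{Lie}, $[\zeta]_{U'}\le C\lambda^{-1/4}$ for each fixed $U'\Subset Q_1$, so $\zeta$ is an admissible test function in (V).

Put $\tau=c_1/(32C_1)$ and $\tilde\zeta=\zeta/(8C_1)-\tau(2-t)$. Suppose that $w^--\tilde\zeta$ has a negative infimum in $Q_1\cap\{t\ge-\frac12\}$. This infimum is attained at a point where $\tilde\zeta>0$, hence in a fixed compact subset of $Q_1$. At that point $w^-<\tilde\zeta<\frac14$. So $\chi=0$ there, and $L\tilde\zeta=\tau\beta^2/(1-\beta)+o(1)$, which contradicts (V). Thus $w^-\ge\tilde\zeta\ge\tau$ in $Q_{1/4}$.

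In the other case $w^-\le\frac12$ on half of $B_{1/2}\times(\frac12,\frac34)$. We then use a mollifier supported in $\{t<0\}$, so that $w^+\le\frac34$ wherever $\chi>0$. The same argument, applied to $1-w^+$, gives $w^+\le1-\tau$ in $Q_{1/4}$.

\step{Step 3}: \emph{proof of the Claim.}
By Step 2 and the Arzel\`a--Ascoli argument, along a subsequence both $w^-$ and $w^+$ converge uniformly in $Q_{1/2}$ to one continuous function $w$. By (V), $w$ is a viscosity solution, and hence a smooth solution, of $L_\infty w=0$. As $|w|\le1$, there is a polynomial $p$ such that
\[
L_\infty p=0,\qquad |p|\le C_2\ \text{ in }Q_1,\qquad |w-p|\le C_2\|z\|^3\ \text{ in }Q_{1/4},
\]
with $C_2=C_2(d,\beta)$. Fix $\theta$ so that $C_2\theta^3\le\frac12\theta^{2+\sigma}$, and let $C_0=C_2+1$. By \eqref{linear} and the intermediate value theorem, there is $m=o(1)$ such that $P'=P+(p+mt)^r$ satisfies $\F[P'](z_1)=0$. This $P'$ eventually has all the required properties, a contradiction.

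\step{Step 4}: \emph{iteration.}
Fix a small $\eta$, let $\eps=\eta^2$ and $z_1\in Q_{1/4}$, and put $r_j=\theta^j/4$. Choose $P_0=P_*+m(t-t_1)$ with $|m|\le C\eps$ and $\F[P_0](z_1)=0$. The Claim then produces polynomials $P_j$ which satisfy \eqref{local} with $r=r_j$. To see that \eqref{global} holds at each stage, observe that
\[
|P_{i+1}-P_i|\le C\eta r_i^\sigma\max\{r_i,\|z-z_1\|\}^2
\]
everywhere. Summing these bounds, and using \eqref{local} at the previous scales, we get $[P_j-P_*]_{Q_1}\le C\eta$ and $|h^\pm-P_j|\le C\eta\max\{r_j,\|z-z_1\|\}^{2+\sigma}$ in $Q_1$. This implies \eqref{global} if $\eta$ is small.

The $P_j$ converge to a polynomial $P_{z_1}$ with $\F[P_{z_1}](z_1)=0$, $[P_{z_1}-P_*]_{Q_1}\le C\eta$ and $|h^\pm-P_{z_1}|\le C\eta\|z-z_1\|^{2+\sigma}$. Since $z_1\in Q_{1/4}$ is arbitrary, the proposition follows from the pointwise characterization of H\"older classes.
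\end{proof}

\begin{proof}[Proof of Theorem \ref{epsreg}]
Here $C$ depends only on $d$ and $\beta$, and $\eps$ is much smaller than $\kappa$.

\step{Step 1}: \emph{the level sets of the potential.}
The set $\Gamma(x)$ is nonempty for $x\in B_K$, and $|c(x,y)-\beta x_d|\le C\eps$ on $\Gamma$. Take a base point over $x_0=(0,-5/\beta)$, and let $X=\{|x'|\le2,\ |\beta x_d|\le2\}$. For $(x,y)\in\Gamma$ with $x\in X$ we have
\[
c(x_0,y)-c(x,y)\le-3/\beta+2+C\eps<0.
\]
So $\psi(y)<c(x,y)$, and Lemma \ref{potentials} gives
\begin{equation}\label{phi}
c(x,y)\le\varphi(x),\qquad \varphi(\tilde x)\le\max\{\varphi(x),c(\tilde x,y)\},\qquad |\varphi(x)-\beta x_d|\le C\eps.
\end{equation}
If $x,\tilde x\in X$ and $x_d-\tilde x_d\ge5|x'-\tilde x'|$, then $c(\tilde x,y)\le c(x,y)$, and therefore
\begin{equation}\label{phimono}
\varphi(\tilde x)\le\varphi(x).
\end{equation}
For $z\in Q_1$, the set $\{x_d:(x',x_d)\in X,\ \varphi(x',x_d)=t\}$ is thus a compact interval $[h^-(z),h^+(z)]$. The functions $h^\pm$ have the required semicontinuity, lie within $C\eps$ of $P_*$, and satisfy (F2) by \eqref{phimono}.

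\step{Step 2}: \emph{the equation.}
Let $x_d=G(x',y,t)$ solve $c(x,y)=t$. In the bounded region that we use, $G$ is $C\eps$-close in $C^3$ to $t+y_d-\frac12|x'-y'|^2$. So the system $G=a$, $\nabla G=q$ determines $y=\Y(z,a,q)$. Evaluating at this $y$, we set
\[
A=D^2G,\qquad b=\partial_tG,\qquad H=|\det\partial_y(\nabla G,G)|\,\frac{f(x',a)}{g(y)}.
\]
Then (F1) holds with $C\eps$ in place of $\eps$.

Let $\xi$ be smooth with $[\xi-P_*]_{Q_1}\le2\kappa$, and let $D=\{(x',\xi(z)):z\in Q_1\}\subset X$. For $x=(x',\xi(z))\in D$ define
\[
\varphi_\xi(x)=t,\qquad T_\xi(x)=\Y(z,\xi(z),\nabla\xi(z)).
\]
Thus $c(x,T_\xi x)=\varphi_\xi(x)$. Differentiating the identities $\nabla G=\nabla\xi$ and $G=\xi$ with respect to $(x',t)$, we obtain a block triangular matrix with diagonal blocks $D^2\xi-A$ and $\partial_t\xi-b$. Hence
\begin{equation}\label{jacobian}
g(T_\xi)\,|\det DT_\xi|=e^{\F[\xi]}f.
\end{equation}
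If $y=T_\xi(x_1',\xi(z_1))$, the function $\xi-G(\cdot,y,\cdot)$ is uniformly convex in $x'$ and uniformly increasing in $t$, and it vanishes at $z_1$ together with its gradient in $x'$. Therefore
\begin{equation}\label{convex}
\xi(z)-G(x',y,t)\ge C^{-1}\big(|x'-x_1'|^2+t-t_1\big)\qquad\text{for }t\ge t_1.
\end{equation}
It follows that $T_\xi$ is injective and that $\varphi_\xi(x)\le\max\{\varphi_\xi(p),c(x,T_\xi p)\}$ for $x,p\in D$. Together with \eqref{phi} this gives the key inequality
\begin{equation}\label{key}
x,p\in D,\ \ (x,T_\xi p)\in\Gamma\ \Longrightarrow\ \max\{\varphi(p),\varphi_\xi(x)\}\le\max\{\varphi(x),\varphi_\xi(p)\}.
\end{equation}
Finally, $|T_\xi-\Lambda_\beta|\le C\kappa$. So if $S\subset D\cap\{|x'|\le\frac23,\ |\beta x_d|\le\frac23\}$, then $\Gamma^{-1}(T_\xi S)\subset D$, and $\Gamma(S)\subset T_\xi(D)$ by Brouwer's theorem.

\step{Step 3}: \emph{proof of \textup{(F3)}.}
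Let $\xi_0$ touch at $z_0\in Q_{1/2}$ as in (F3), and put $x_*=(x_0',\xi_0(z_0))$ and $\rho(z)=|x'-x_0'|^2+t-t_0$.

\step{Case 1}: $\xi_0\le h^-$ and $\F[\xi_0](z_0)>0$. Let $\xi=\xi_0-\alpha\rho+s$, with $0<s\ll\alpha\ll1$, and
\[
S=\{x\in D:\varphi>\varphi_\xi,\ \varphi\ge t_0\},\qquad S'=\{x\in D:\varphi\ge\varphi_\xi,\ \varphi\ge t_0\}.
\]
The sets $\{\varphi=\varphi_\xi\}$ are disjoint for different $s$, so we may choose $s$ such that $S'\setminus S$ is negligible. We have $\varphi(x_*)=t_0>\varphi_\xi(x_*)$, so $S$ has positive measure by \eqref{phimono}. If $x\in S'$ and $t=\max\{\varphi_\xi(x),t_0\}$, then
\[
\xi_0(x',t)\le h^-(x',t)\le x_d\le\xi(x',t).
\]
Hence $\rho(x',t)\le s/\alpha$, and $S'$ shrinks to $x_*$ as $s\to0$. In particular $\F[\xi]>0$ at the points that correspond to $S'$.

Let $p\in S$ and $(x,T_\xi p)\in\Gamma$. By \eqref{key} we get first $\varphi(x)\ge\varphi(p)>\varphi_\xi(p)$, and then $\varphi_\xi(x)\le\varphi(x)$. So $x\in S'$. It follows that $\int_{T_\xi S}g\le\int_{S'}f=\int_Sf$, which contradicts \eqref{jacobian}.

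\step{Case 2}: $\xi_0\ge h^+$ and $\F[\xi_0](z_0)<0$. Let $\xi=\xi_0+\alpha\rho-s$ and
\[
S=\{x\in D:\varphi<\varphi_\xi,\ \varphi_\xi\ge t_0\},\qquad S'=\{x\in D:\varphi\le\varphi_\xi,\ \varphi_\xi\ge t_0\},
\]
again with $S'\setminus S$ negligible. By (F2), $\xi<h^-$ at the points near $z_0$ with $t>t_0$, so $S$ has positive measure. If $x\in S'$ and $t=\varphi_\xi(x)$, then $\xi(x',t)=x_d\le h^+(x',t)\le\xi_0(x',t)$. So $S'$ shrinks to $x_*$.

Let $x\in S$ and $y\in\Gamma(x)$, and write $y=T_\xi p$. By \eqref{key} we get $\varphi_\xi(p)\ge\varphi_\xi(x)>\varphi(x)$, and then $\varphi(p)\le\varphi_\xi(p)$. So $p\in S'$. It follows that $\int_{S'}f=\int_Sf\le\int_{T_\xi S'}g$, which again contradicts \eqref{jacobian}.

\step{Step 4}: \emph{conclusion.}
Proposition \ref{flat} applies. The set $O=\{(x',h(z)):z\in Q_{1/4}\}$ is a neighbourhood of $0$, on which $\varphi$ is of class $C^1$. Let $(x,y)\in\Gamma$ with $x\in O$, and let $t=\varphi(x)$. By \eqref{phi}, $G(\cdot,y,t)\le h(\cdot,t)$ and $h(x',t)=x_d\le G(x',y,t)$. So these two functions are tangent at $x'$, and
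\[
y=\Y(z,h(z),\nabla h(z)).
\]
This is a $\frac12$-H\"older function of $x$. Inequality \eqref{convex} holds for $h$ in $Q_{1/4}$. For two pairs $(x,y),(x_1,y_1)$ of $\Gamma$ over $O$ with $t\ge t_1$, it gives
\[
|x'-x_1'|^2+t-t_1\le C\big(G(x',y,t)-G(x',y_1,t)\big)\le C|y-y_1|.
\]
So the map is injective, with a $\frac12$-H\"older inverse. If $f$ and $g$ are smooth, then $h$ is a $C^{2+\sigma,1+\sigma/2}$ solution of a uniformly parabolic equation with smooth coefficients. It is smooth by the Schauder theory \cite{Lie}, and the map has nonzero Jacobian by \eqref{jacobian}.
\end{proof}

\section{On the critical set}\label{sec:crit}

Proposition \ref{critical} follows from the two lemmas of this section.

\begin{lmm}
Under the assumptions of Proposition \ref{critical}, $c$ is constant on $\Gamma$ over a neighbourhood of $\bar x$.
\end{lmm}

\begin{proof}
Let $\K$ be the cone of Lemma \ref{cone}, and let $e\in\K$. On each line parallel to $e$, the function $u$ plus a linear function is nondecreasing near $\bar x$. Since $\nabla u=0$ almost everywhere, $u$ itself is nondecreasing on almost every such line. Approximating an arbitrary segment by segments on these lines, and using \eqref{conemono} at the two ends, we get $u(x)\le u(x_1)$ whenever $x_1-x\in\K$.

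Take a base point with $x_0\in\bar x-\K$ close to $\bar x$. For a simple pair $(x,y)$ near $(\bar x,\bar y)$ we have $u\le u(x)$ on $[x_0,x]$, and
\[
\varphi(x)\le c(x,y_0)<c(x_0,y_0)\le u(x).
\]
Lemma \ref{potentials} gives $\psi(y)=u(x)=u^*(y)$. So the Lipschitz function $\psi$ agrees with $u^*$ almost everywhere near $\bar y$, and its gradient vanishes almost everywhere there. Hence it is constant near $\bar y$, and the lemma follows.
\end{proof}

When the cost is constant on $\Gamma$ there is no time variable. Each hypersurface of a suitable family then solves an elliptic equation.

\begin{lmm}
If $c=\bar t>0$ on $\Gamma$ over a nonempty open set $O\subset\Omega$, then $O$ meets $R$.
\end{lmm}

\begin{proof}
Take normal coordinates at a simple pair over $O$. Choose small boxes $X=X'\times J\subset O$ and $Y$ around the origin such that $\partial_{x_d}c>0>\partial_{y_d}c$ on $\overline X\times\overline Y$, and such that $c(x,y)=\bar t$ has a solution $x_d=G(x',y)\in J$ for $(x',y)\in\overline{X'}\times\overline Y$. For small $(x',a,q)$ define $\Y$, $A$ and $H$ as in Section \ref{sec:flat}, now without $t$. The set $\Gamma_0=\Gamma\cap(X\times Y)$ contains all pairs of $\Gamma$ for which $x$ or $y$ is close to $0$, and $x_d=G(x',y)$ on $\Gamma_0$.

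\step{Step 1}: \emph{leaves.}
A \emph{leaf} is a function $h$ on $\overline{X'}$ which is the supremum of a nonempty family of functions $G(\cdot,y)$, $y\in Y$, and which satisfies
\begin{equation}\label{leaf}
(x,y)\in\Gamma_0,\ \ x_d<h(x')\ \Longrightarrow\ G(\cdot,y)\le h.
\end{equation}
Leaves are uniformly semiconvex, and the maximum of two leaves is a leaf.

For $y\in Y$, let $h_y$ be the supremum of the functions $G(\cdot,y_k)$ over all chains $(x_1,y_1),\dots,(x_k,y_k)\in\Gamma_0$, $k\ge0$, such that $c(x_i,y_{i-1})<\bar t$ for all $i$, where $y_0=y$. Then $h_y$ is a leaf and $h_y\ge G(\cdot,y)$. If $(x,y)\in\Gamma_0$, then $h_y(x')=x_d$. Otherwise $c(x,y_k)<\bar t$ for some chain, and the resulting cycle would violate the ICM condition.

\step{Step 2}: \emph{comparison.}
Let $h$ be a leaf, and let $\xi$ be smooth with $\xi(x_0')=h(x_0')$. Assume that $(x_0',\xi(x_0'),\nabla\xi(x_0'))$ is small, let $y_0$ be its image under $\Y$, and assume that $D^2\xi-A>0$ at $x_0'$. We claim the following.
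\begin{enumerate}[(a)]
\item If $\xi\ge h$ near $x_0'$, then $\det(D^2\xi-A)\ge H$ at $x_0'$.
\item If $\xi\le h$ near $x_0'$ and $G(\cdot,y_0)<h$ on $\overline{X'}\setminus\{x_0'\}$, then $\det(D^2\xi-A)\le H$ at $x_0'$.
\end{enumerate}
Suppose not. By adding $\pm\alpha|x'-x_0'|^2$ to $\xi$, we may assume that the contact is strict. The map
\[
T_\xi(x',\xi(x')+m)=\Y(x',\xi(x')+m,\nabla\xi(x'))
\]
is a diffeomorphism from a neighbourhood of $x_0=(x_0',\xi(x_0'))$ onto a neighbourhood of $y_0$. As in \eqref{jacobian}, $g(T_\xi)|\det DT_\xi|=f\det(D^2\xi-A)/H$. Moreover, if $p=(p',\xi(p')+m)$ is close to $x_0$, then $G(\cdot,T_\xi p)\le\xi+m$ in a fixed neighbourhood of $x_0'$.

In case (a), let $S$ be the set of $x$ near $x_0$ with $\xi(x')-s<x_d<h(x')$. It is open and nonempty, and it shrinks to $x_0$ as $s\to0$. If $x\in S$ and $y\in\Gamma(x)$, then $G(\cdot,y)\le h$. As $s\to0$, any limit of such functions is tangent to $\xi$ at $x_0'$, so $y\to y_0$ by (A3). We may therefore write $y=T_\xi p$. Then $x_d\le\xi(x')+m$, so $m>-s$, and $p_d=G(p',y)\le h(p')$. Thus $p$ lies in $S$ or on the graph of $h$. This gives $\mu(S)\le\nu(T_\xi S)$, a contradiction.

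In case (b), let $S$ be the set of $x$ near $x_0$ with $h(x')<x_d<\xi(x')+s$. Let $p\in S$, $y=T_\xi p$ and $x\in\Gamma^{-1}(y)$. Since $G(p',y)>h(p')$, \eqref{leaf} gives $G(x',y)=x_d\ge h(x')$. By the assumption on $y_0$, the point $x'$ tends to $x_0'$ as $s\to0$. Hence $x_d\le\xi(x')+m<\xi(x')+s$. This gives $\nu(T_\xi S)\le\mu(S)$, a contradiction.

\step{Step 3}: \emph{a good point on one leaf.}
Let $h_0$ be the leaf $h_y$ for $y=0$, and let $x'$ be a point near $0$ at which $h_0$ is differentiable. Approaching $(x',h_0(x'))$ from below and using \eqref{leaf}, we find $y(x')\in\Gamma(x',h_0(x'))$ such that $G(\cdot,y(x'))$ touches $h_0$ from below at $x'$. The point $y(x')$ is close to $0$, and it equals $\Y(x',h_0,\nabla h_0)$.

By Alexandrov's theorem, at almost every such $x'$ the function $h_0$ has a second order expansion and its gradient is differentiable. There $M=D^2h_0-A\ge0$, and (a) shows that $\det M\ge H>0$. The derivative of $y(\cdot)$ is $(\partial_q\Y)M$, and at the origin the first $d-1$ rows of $\partial_q\Y$ form the identity, by \eqref{normal}. So the first $d-1$ components of $y(\cdot)$ have nonzero Jacobian almost everywhere near $0$.

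The points $y(x')$ lie on the set $\Sigma=\{y:\max_{\overline{X'}}(G(\cdot,y)-h_0)=0\}$, which near $0$ is a Lipschitz graph over $y'$. By Rademacher's theorem and the area formula, we can choose an Alexandrov point $\bar x'$ near $0$ such that $\Sigma$ has a tangent plane at $\bar y=y(\bar x')$. If $G(\cdot,\bar y)$ touches $h_0$ at $x'$, and $x=(x',h_0(x'))$, then $c(x,\cdot)\ge\bar t$ on $\Sigma$, with equality at $\bar y$. So $\nabla_yc(x,\bar y)$ is normal to $\Sigma$, and (A3) shows that $\bar x'$ is the only contact point. Now (b) applies, and gives $\det M=H$ at $\bar x'$.

\step{Step 4}: \emph{the nearby leaves are regular.}
Let $P$ be the second order Taylor polynomial of $h_0$ at $\bar x'$. For a leaf $h\ge h_0$ put
\[
w(x')=r^{-2}(h-P)(\bar x'+rM^{-1/2}x').
\]
These functions are uniformly semiconvex, and the function $w_0$ that corresponds to $h_0$ tends to $0$ locally uniformly as $r\to0$. In the new variables, (a) and (b) compare $\det(D^2\xi-A_r)$ with $H_r$, where $(A_r,H_r)\to(-I,1)$ in $C^{0,\sigma}_{\rm loc}$. Fix $\kappa\le1/100$, small enough for Section \ref{sec:flat} with $\beta=\frac12$.
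\begin{enumerate}
\item[($*$)] Let $\varrho\ge1$ be fixed and let $r$ be small. If $\|\xi\|_{C^2(B_\varrho)}\le\kappa$ and $\xi$ touches $w$ in $B_\varrho$ from above (from below) at $x_0'\in B_{\varrho/2}$, then $\det(D^2\xi-A_r)\ge H_r$ (respectively $\le H_r$) at $x_0'$.
\end{enumerate}
Only the additional hypothesis of (b) has to be checked. Note that $y_0\to\bar y$ as $r\to0$. In a small fixed neighbourhood of $\bar x'$ we have, after rescaling, $w\ge w_0\ge-\kappa|x'|^2$, and the rescaling $\tilde G$ of $G(\cdot,y_0)$ satisfies $D^2\tilde G\le-\frac12I$. Hence $\tilde G<\xi\le w$ in $B_\varrho\setminus\{x_0'\}$, while for $|x'|\ge\varrho$
\[
\tilde G(x')\le\kappa+\kappa|x'-x_0'|-\tfrac14|x'-x_0'|^2<-\kappa|x'|^2.
\]
Outside that neighbourhood $G(\cdot,y_0)<h_0\le h$, because $\bar x'$ is the only contact point of $G(\cdot,\bar y)$. This proves ($*$).

Next, let $r_k\to0$, and let $h_k\ge h_0$ be leaves whose rescalings satisfy $w_k(p_k)\to0$ for some $p_k\in B_1$. We show that $w_k\to0$ locally uniformly. Suppose that, along a subsequence, $w_k\ge\alpha>0$ in a ball $B_s(p)$. Consider the Hopf barrier
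\[
\xi=\alpha'\big(e^{-a|x'-p|^2}-e^{-a(|p|+2)^2}\big).
\]
For $a$ large, and then $\alpha'$ small, we have $\xi<\alpha$, the $C^2$ norm of $\xi$ is small, and $\det(I+D^2\xi)>1$ on $\overline B_{|p|+2}(p)\setminus B_s(p)$. The minimum of $w_k-\xi$ over a large ball is negative and bounded away from $0$, as one sees at $p_k$. Since $w_k\ge-o(1)$, it is attained in this annulus, and we contradict ($*$). Thus $\inf w_k\to0$ on every ball, and uniform semiconvexity gives the locally uniform convergence.

Consequently, for any $\eps>0$ we can fix $r$ so small that every leaf $h\ge h_0$ with $w\le w_0+r$ at some point of $B_1$ satisfies $|w|\le\eps$ in $B_2$. By semiconvexity, $w$ is then $5$-Lipschitz in $B_1$. The pair $h^\pm=w(x')+2t$ is a $C\eps$-flat solution for $\beta=\frac12$, with coefficients $A_r$, $1$ and $H_r/2$ evaluated at $(x',a-2t,q)$. Indeed, (F3) follows from ($*$), because a function that touches from below in $\{t\ge t_0\}$ has $\partial_t\xi\le2$ at the contact point, and one that touches from above has $\partial_t\xi\ge2$. By Proposition \ref{flat}, $w\in C^2(B_{1/4})$ and $|w|+|\nabla w|+|D^2w|\le\kappa$ there.

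\step{Step 5}: \emph{conclusion.}
Consider the nonempty open set
\[
O_1=\{x:\ x'\in\bar x'+rM^{-1/2}B_{1/4},\ \ h_0(x')<x_d<h_0(x')+r^3\}.
\]
Let $x\in O_1$ and $y,\tilde y\in\Gamma(x)$. The leaf $\max\{h_0,h_y,h_{\tilde y}\}$ passes through $x$, so it is differentiable at $x'$ by Step 4. Both $G(\cdot,y)$ and $G(\cdot,\tilde y)$ touch it there, so $y=\tilde y$ by (A3), and this point is close to $\bar y$. If $x,\tilde x\in O_1$ have the same image $y$, then $G(\cdot,y)$ touches the leaf $h=\max\{h_0,h_y\}$ at $x'$ and at $\tilde x'$. By Step 4, $h-G(\cdot,y)$ is strictly convex on the base of $O_1$, so $x=\tilde x$. Thus $\Gamma$ over $O_1$ is the graph of an injective map, which is continuous by compactness, and $O_1\subset R$.
\end{proof}

\section{Some examples}

We first list some admissible costs. We then show that neither smoothness nor continuity extends to almost every critical point.

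\begin{xpl}
Let $N$ be a norm which is smooth away from $0$, with $D^2(N^2)>0$. The cost $c(x,y)=N(y-x)$ satisfies (A2), because $D^2N$ is positive definite on $(\nabla N)^\perp$. It satisfies (A3), because a point of a sphere of $N$ is determined by its outer normal. Both conditions are invariant under separate changes of the variables $x$ and $y$. So they also hold for $N(F_2(y)-F_1(x))$, where $F_1$ and $F_2$ are smooth diffeomorphisms of $\R^d$.
\end{xpl}

In the remaining examples $c(x,y)=|x-y|$, and $\overline\Omega$ and $\overline{\Omega^*}$ are disjoint.

\begin{xpl}\label{notC1}
\emph{There are uniform measures for which \textup{(P$_\infty$)} has a unique minimizer, given by a map that is not $C^1$ on any open set.}

Let $\vartheta:\R\to\R$ be $\frac1{10}$-Lipschitz and not $C^1$ on any interval, and put $n(s)=e_1\sin\vartheta(s)+e_d\cos\vartheta(s)$. For $x\in B_3$ the function $s\mapsto s-x\cdot n(s)$ is uniformly increasing. So the equations
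\[
x\cdot n(s)=s\qquad\text{and}\qquad y\cdot n(s)=s+2
\]
define Lipschitz functions $s(x)$ and $s^*(y)$ on $B_3$. Let $\Omega=B_{1/2}$, $T(x)=x+2n(s(x))$ and $\Omega^*=T(\Omega)$. Then $s^*\circ T=s$, so $T$ is bi-Lipschitz. Since $\nabla s$ is parallel to $n$, and $n$ is orthogonal to $dn/ds$, we have $\det DT=1$ almost everywhere. Thus $T$ transports the uniform measure $\mu$ on $\Omega$ to the uniform measure $\nu$ on $\Omega^*$.

If $|x-y|\le2$, then $y\cdot n(s(x))\le s(x)+2$. Hence $s^*(y)\le s(x)$, with equality only for $y=T(x)$. As $\int s^*\,d\nu=\int s\,d\mu$, the plan induced by $T$ is the only plan with cost at most $2$. It is therefore the unique minimizer, and in particular it is ICM. If $T$ were $C^1$ on an open set, then so would be $n(s(x))$ and $s(x)=x\cdot n(s(x))$. Since $\nabla s\ne0$, the function $\vartheta$ would be $C^1$ on an interval.
\end{xpl}

\begin{xpl}\label{fat}
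\emph{Let $\sigma<\frac12$. There are densities of class $C^{0,\sigma}$ on two unit cubes, with values in $[\frac12,\frac32]$, and an ICM plan between them for which the measure of $R$ is as small as we wish.}

It is enough to treat $d=2$, since the product with the identity of $(0,1)^{d-2}$ preserves the ICM property. Let $\Omega=(0,1)^2$ and $\Omega^*=\Omega+2e_2$. Let $\mathcal C\subset[0,1]$ be a Cantor set of measure close to $1$ that contains $0$ and $1$. Denote its gaps by $I_j$, their centres by $m_j$ and their lengths by $\ell_j$. Fix $0<\eta<\frac12-\sigma$ and put $w_j=\ell_j^\eta$. Let $\chi:\R\to[0,1]$ be smooth and $4$-periodic, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,3]$. Define $F=0$ for $x_2\in\mathcal C$, and
\[
F(x)=\frac12\,\ell_j^\sigma\,\chi\Big(\frac{x_1}{w_j}\Big)\sin\frac{2\pi(x_2-m_j)}{\ell_j}\qquad\text{for }x_2\in I_j.
\]
Then $F\in C^{0,\sigma}$. We take $f=1+F$ and $g=1-F(\cdot-2e_2)$.

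The restrictions of $\mu$ to the strip $(0,1)\times I_j$ and of $\nu$ to its translate by $2e_2$ are mirror images of each other in the line $x_2=m_j+1$. The monotone rearrangement along vertical lines transports one to the other with cost at most $2$. Average a minimizer of (P$_p$) between these restrictions with its mirror image, and let $p\to\infty$ along a subsequence. We obtain an ICM plan $\gamma_j$ with cost at most $2$, which is invariant under the reflection combined with the exchange of $x$ and $y$.

Let $\gamma$ be the sum of the $\gamma_j$ and of the plan that translates $(0,1)\times\mathcal C$ by $2e_2$. The strips and the lines $x_2=a$, $a\in\mathcal C$, form blocks ordered by height. A cycle that is not contained in one block reassigns some $x_i$ to the target of a higher block, at a cost of at least $2$. So $\gamma$ is ICM.

Fix $j$ with $\ell=\ell_j$ small, write $w=w_j$, and let $J=[(4i-1)w,(4i+4)w]\subset(0,1)$ for some integer $i$. We claim that $\Gamma$ is not a graph over $J\times\overline{I_j}$. Suppose that it is. Describe a pair of $\supp\gamma_j$ by $(p,a;q,b)$, where $p=x_1$, $q=y_1$, and $a,b\in[1-\frac\ell2,1+\frac\ell2]$ are the distances of $x$ and $y$ from the mirror. The squared cost is $(p-q)^2+(a+b)^2\le4$, so $|p-q|\le2\sqrt\ell$. The reflected pair $(q,b;p,a)$ also belongs to $\supp\gamma_j$. For $p\in J$, the point $(q,b)$ is a continuous function of $(p,a)$.

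If $a=b$, the ICM condition for the pair and its reflection forces $p=q$. Call such a point $(p,a)$ fixed. By the intermediate value theorem there is a fixed point for each $p\in J$. For two fixed points with $a\ge\tilde a$, the ICM condition reads $4a^2\le(p-\tilde p)^2+(a+\tilde a)^2$, and so
\[
a-\tilde a\le(p-\tilde p)^2.
\]
Hence the fixed points over $J$ form a horizontal segment $a=a_0$. By continuity, $b>a$ when $a<a_0$, and $b<a$ when $a>a_0$. Applying this also to the reflected pair we see that, if $p,q\in J$, then $a<a_0$ is equivalent to $b>a_0$, and $a>a_0$ is equivalent to $b<a_0$.

Let $J_0=[4iw,(4i+1)w]$ and $J_1=J_0+2w$, and put
\[
\Delta_k=\mu(p\in J_k,\ a<a_0)-\mu(p\in J_k,\ a>a_0),\qquad k=0,1,
\]
the measures being taken inside the strip. The two sides of the fixed segment are exchanged, with lateral displacements of at most $2\sqrt\ell\le w$. Therefore $|\Delta_k|\le8\ell^{3/2}$. On the other hand,
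\[
\Delta_0=2w(a_0-1),\qquad \Delta_1-\Delta_0=\frac{\ell^{1+\sigma}w}{2\pi}\Big(1+\cos\frac{2\pi(1-a_0)}\ell\Big).
\]
The first identity gives $|a_0-1|\le\ell/4$ for small $\ell$. The second then gives $\ell^{1+\sigma+\eta}\le32\pi\ell^{3/2}$, which is false for small $\ell$. This proves the claim.

Every neighbourhood of a point of $\Omega\cap((0,1)\times\mathcal C)$ contains such rectangles $J\times\overline{I_j}$. So $T$ has no continuous representative near any of these points, and the measure of $R$ is at most $1-|\mathcal C|$.
\end{xpl}

\begin{rmk}
A single thin strip of Example \ref{fat} gives smooth positive densities on two closed rectangles, with a discontinuous ICM map between them. Thus convexity of the domains does not give continuity for $W_\infty$, as it does for the quadratic cost \cite{Caf}.
\end{rmk}

\end{document}
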